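\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bE}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cperf}{c^{\mathrm{perf}}_X}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title{The Classification of Infinite Staircases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which closed rational symplectic 4-manifolds and which convex toric domains have an infinite staircase in their ellipsoid embedding function. The symplectic class is arbitrary, and the domain may have infinitely many weights. A staircase exists exactly when the accumulation point is irrational and unobstructed, unless perfect classes are tight on both sides of it or the target lies in one explicit family of conic bundles. We also decide on which sides of this point the steps lie. For closed targets, almost toric fibrations give the optimal embeddings everywhere to its left.
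\end{abstract}

\maketitle

\section{Introduction}

This article decides when the ellipsoid embedding function of a rational symplectic 4-manifold, or of a convex toric domain, has an infinite staircase. Staircases have mostly been found one family at a time, by writing down a recursive sequence of obstructions and matching it with embeddings, such as those that Casals and Vianna obtain from polytope mutations \cite{CV}. We show that no sequence has to be guessed: the behaviour of the function at one point forces the steps to exist. The general argument occupies Sections \ref{sec:prelim} and \ref{sec:steps}.

That argument leaves open the targets whose symplectic class is a positive combination of $c_1$ and certain cuspidal curves. These are governed by a product of shears in $SL(2,\Z)$, and they include the one exceptional family in the classification. They are studied in Section \ref{sec:relations}.

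\subsection{Context and Results}
A \emph{target} $X$ is either a closed rational symplectic 4-manifold, or the convex toric domain over a compact convex region in $\R^2_{\geq0}$, as in \cite{CGMM}. A target has a symplectic class $\omega$, recalled in Subsection \ref{ssec:exceptional}, and we set $V=\omega^2$ and $P=c_1\cdot\omega$. For a domain, these are twice the area and the affine perimeter of the region. Put
$$E(s,t)=\{\pi|z_1|^2/s+\pi|z_2|^2/t<1\},\qquad c_X(a)=\inf\{\sigma: E(a,1)\hookrightarrow(X,\sigma\omega)\},\quad a\geq1,$$
where embeddings are symplectic. Volume gives $c_X(a)\geq\nu_X(a):=\sqrt{a/V}$, and $a$ is \emph{unobstructed} if equality holds.

\begin{definition}
The target $X$ has an \emph{infinite staircase} if $c_X$ has infinitely many non-smooth points.\hfill$\Box$
\end{definition}

The first staircase was found by McDuff and Schlenk for the ball \cite{MS}. Further ones appear in \cite{FM,CGK,CV,CGHMP}, and infinite families with irrational symplectic classes in \cite{Usher,BHM,MM,MMW,CGMM}. The basic general result is a necessary condition.

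\begin{thm}[{\cite[Theorem 1.13 and \S1.4]{CGHMP}, \cite[\S1.2]{CGMM}}]\label{thm:acc}
Suppose that $X$ has an infinite staircase. Then there are real numbers $s\geq t>0$ with
$$s+t=P,\qquad st=V.$$
The non-smooth points of $c_X$ converge to $a_0:=s/t$, and $a_0$ is unobstructed.\hfill$\Box$
\end{thm}

Whenever such $s,t$ exist, we call $a_0$ the \emph{accumulation point} of $X$. Note that $\nu_X(a_0)=1/t$. We say that $X$ has an \emph{ascending}, respectively \emph{descending}, staircase if infinitely many non-smooth points lie to the left, respectively right, of $a_0$.

For one-point blow-ups of $\CP^2$, Magill, Pires and Weiler proved that there is a staircase if and only if $a_0$ is irrational and unobstructed \cite{MPW}. This criterion fails for irrational ellipsoids \cite{CGMM}. Cristofaro-Gardiner, Magill and McDuff ask whether a general classification is possible, and whether the accumulation point of a staircase must be irrational \cite[\S1.4]{CGMM}. Our answer needs one definition and one example.

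\begin{definition}\label{def:tight}
Let $p,q\geq1$ be coprime, and let $W_j$ be the sides of the squares in the greedy tiling of a $p\times q$ rectangle. A triple $(A;p,q)$ with $A\in H_2(X)$ is a \emph{perfect class} if $A-\sum_jW_je_j$ is an exceptional class in a blow-up of $X$ with exceptional divisors $e_j$. Its \emph{centre} is $p/q$. It is a \emph{left} class if $p/q<a_0$, and a \emph{right} class if $p/q>a_0$. It is \emph{tight} if
$$\omega(A)=\min(pt,qs).\eqno\Box$$
\end{definition}

\begin{example}\label{ex:M}
For $\lambda>1$, let $M_\lambda$ be the blow-up of $S^2(1)\times S^2(\lambda)$ in four balls of capacity $1/2$. Here $t=1$ and $a_0=2\lambda-1$. If $A$ is the class of the factor of area $1$, then $(A;1,1)$ is a tight left class, and $\omega=\frac12c_1+(\lambda-1)A$. We shall see that $a_0$ is unobstructed for every $\lambda$.\hfill$\Box$
\end{example}

A domain with finitely many weights has the same embedding function as a closed rational manifold, and we identify the two. Our main result is the following.

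\begin{thm}\label{thm:main}
A target $X$ has an infinite staircase if and only if all of the following hold:
\begin{itemize}
\item[(i)] the accumulation point $a_0$ exists, is unobstructed, and is irrational;
\item[(ii)] $X$ does not have both a tight left class and a tight right class;
\item[(iii)] $X$ is not a rescaling of any $M_\lambda$.
\end{itemize}
\end{thm}

In particular, no staircase accumulates at a rational number. Theorem \ref{thm:main} follows from a statement that treats the two sides of $a_0$ separately.

\begin{thm}\label{thm:sides}
Suppose that $a_0$ exists and is unobstructed. If $a_0$ is rational, then $X$ has no infinite staircase. If $a_0$ is irrational, then:
\begin{itemize}
\item[(i)] $X$ has an ascending staircase if and only if it has no tight left class;
\item[(ii)] $X$ has a descending staircase if and only if it has no tight right class and is neither a monotone closed manifold nor a rescaling of some $M_\lambda$.
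\end{itemize}
\end{thm}

\begin{remark}
Let $X$ be closed, and suppose that no positive integer multiple of $t$ is a period of $\omega$. Then the same holds for $s=P-t$, so there are no tight classes, and $a_0$ is irrational. Thus a single full filling by $E(s,t)$ forces an ascending staircase. It also forces a descending one, unless $X$ is monotone.\hfill$\Box$
\end{remark}

Our last result describes the steps and the embeddings on the left of $a_0$. For $P>0$, put
$$\ell_X(a)=\frac{1+a}{P},\qquad \cperf(a)=\sup_{(A;p,q)\text{ perfect}}\frac{\min(p,qa)}{\omega(A)}.$$

\begin{thm}\label{thm:visible}
Let $X$ be a target with $P>0$.
\begin{itemize}
\item[(i)] We have $\cperf\leq c_X\leq\max(\cperf,\ell_X)$. In particular, $c_X=\cperf$ on $[1,a_0)$ whenever $a_0$ exists.
\item[(ii)] Let $X$ be closed and $\sigma>\max(c_X(a),\ell_X(a))$. Then $(X,\sigma\omega)$ has an almost toric fibration whose base contains the moment triangle of $E(a,1)$, at a toric vertex and free of nodes.
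\end{itemize}
\end{thm}

Since $\ell_X\leq\nu_X$ on $[1,a_0]$, every ascending staircase consists of horizontal segments and segments of lines through the origin. For closed targets, all of its embeddings are approximated by the almost toric triangles used in \cite{CV}.

\begin{remark}
As in \cite{MPW}, the classification is in terms of conditions at the single point $a_0$. We do not list the classes $\omega$ for which $a_0$ is unobstructed; this set is already fractal for one-point blow-ups \cite{MMW}. Nor do we claim that the fibrations in Theorem \ref{thm:visible} are reached by mutating a prescribed polygon.\hfill$\Box$
\end{remark}

{\bf Organization.} Section \ref{sec:prelim} sets up a numerical criterion for concave polygons and proves Theorem \ref{thm:visible}. Section \ref{sec:steps} proves Theorems \ref{thm:main} and \ref{thm:sides}, assuming Theorem \ref{thm:relation}. Section \ref{sec:relations} proves Theorem \ref{thm:relation}.\hfill$\Box$

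\medskip
{\bf Relation to earlier work.} The closest result is \cite{MPW}, which builds on the explicit descriptions in \cite{BHM,MM,MMW}. Some rational accumulation points are excluded individually in \cite{CG22,CGHMP,MPW}. Mutations were brought to this problem in \cite{CV,CGHMP}. Magill studies their relation to perfect classes and to full fillings at the accumulation point \cite{Ma1,Ma2,Ma3}. The use of nodal anticanonical curves and unicuspidal curves is due to McDuff and Siegel \cite{MSi}, and Evans constructs ellipsoid embeddings from ample classes \cite{Evans}. Proposition \ref{prop:nef} is a form of the known description of the nef cone of a generic anticanonical pair \cite{GHK,Friedman}. Theorem \ref{thm:visible}(ii) rests on the realization theorem of Li, Min and Ning \cite{LMN}. The new ingredients are the perturbation argument of Section \ref{sec:steps}, which tests $X$ with concave polygons having two outer edges, and the monodromy analysis of Section \ref{sec:relations}.\hfill$\Box$

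\section{Preliminaries}\label{sec:prelim}

In this section we recall the obstructions to ellipsoid embeddings, and show that under a perimeter condition only perfect classes are needed.

\subsection{Exceptional Classes}\label{ssec:exceptional}
We identify homology with cohomology. If $X$ is closed, then by \cite{LL} we may identify $(H_2(X),c_1)$ with the corresponding data for $\CP^1\times\CP^1$ or a complex blow-up of $\CP^2$, with $\omega$ in the forward positive cone. A domain has a weight expansion $(b;b_1\geq b_2\geq\cdots)$ with $\sum b_i<\infty$. In that case $\omega=bH-\sum b_iH_i$, and $H_2(X)$ denotes the finite integer combinations of the line class $H$ and the exceptional divisors $H_i$.

The form is negative definite on $\omega^\perp$. Hence
\begin{equation}\label{eq:hodge}
\omega(A)^2\geq V A^2\qquad\text{for all }A.
\end{equation}
We write $A^\perp$ for the component of $A$ in $\omega^\perp$.

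Let $w_j(a)$ be the sides of the squares in the greedy tiling of a $1\times a$ rectangle, followed by zeros. Each $w_j$ is piecewise linear with integer coefficients, and $\sum w_j(a)^2=a$. For an exceptional class $\bE=A-\sum m_je_j$ in a blow-up of $X$, with $A\neq0$ and $m\neq0$, put
$$\mu_{\bE}(a)=\frac{\sum m_jw_j(a)}{\omega(A)}.$$

\begin{thm}[\cite{Mc09,LL,CG19,CGHMP,CGMM}]\label{thm:formula}
For every target, $c_X=\max(\nu_X,\sup_{\bE}\mu_{\bE})$. The function $c_X$ is continuous and non-decreasing, and $c_X(a)/a$ is non-increasing.\hfill$\Box$
\end{thm}

Suppose that a domain has finitely many weights. Blowing down the exceptional classes of area zero gives a closed rational manifold with the same $V$, $P$ and $c_X$. This is the identification made in the Introduction. From now on, a target is either \emph{closed} or of \emph{infinite type}.

\begin{lemma}\label{lem:local}
\begin{itemize}
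\item[(i)] If $\mu_{\bE}(a)>\nu_X(a)$, then $-(A^\perp)^2<1$.
\item[(ii)] For each $C$, the supremum of the $\mu_{\bE}$ with $\omega(A)\leq C$ is a maximum of finitely many of them.
\item[(iii)] Near a point where $c_X>\nu_X$, the function $c_X$ is a maximum of finitely many $\mu_{\bE}$.
\item[(iv)] If $c_X$ is smooth on an open interval, then on that interval it is either linear or equal to $\nu_X$.
\end{itemize}
The analogues of (ii) and (iii) hold for $\cperf$.
\end{lemma}

\begin{proof}
We have $|m|^2=A^2+1=\omega(A)^2/V+(A^\perp)^2+1$ and $\sum m_jw_j(a)\leq|m|\sqrt a$. This gives (i). It also bounds $\omega(A)$ when $\mu_{\bE}(a)\geq(1+\delta)\nu_X(a)$, so (iii) follows from (ii).

If $\omega(A)\leq C$, then $A$ and $m$ have bounded norm. There are finitely many possibilities up to permuting the $e_j$ and the $H_i$, and the ordered one gives the largest obstruction. This proves (ii). Perfect classes are treated in the same way, using $A^2=pq-1$ and $\min(p,qa)\leq\sqrt{pqa}$.

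For (iv), the continuous function $c_X''$ vanishes on the closure of $\{c_X>\nu_X\}$ and equals $\nu_X''<0$ elsewhere. By connectedness, only one of the two cases occurs.
\end{proof}

\subsection{Nodal Anticanonical Curves}\label{ssec:nodal}
Let $X$ be closed, and put $k=c_1^2$. We give $X$ a complex structure with an irreducible anticanonical curve $D$ that has one node and meets every curve. For $\CP^1\times\CP^1$, take a nodal curve of bidegree $(2,2)$. Otherwise, blow up very general points of a nodal cubic. Then $D^\perp\to\operatorname{Pic}^0(D)$ is injective, so no curve is disjoint from $D$.

Choose local coordinates at the node in which $D=\{z_1z_2=0\}$. A \emph{toric blow-up} $\pi:Y\to X$ is an iterated blow-up at nodes of the reduced total transform of $D$. It corresponds to a unimodular subdivision of the quadrant. Each interior ray $r=(p,q)$ gives a curve $C_r$, on which $z_1^xz_2^y$ vanishes to order $qx+py$. We keep the name $D$ for the strict transform. The cycle $D+\sum C_r$ is anticanonical.

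By adjunction, any other irreducible curve of negative square in $Y$ is a $(-1)$-curve meeting the cycle once, transversally. If it meets $D$, it comes from a $(-1)$-curve in $X$. If it meets $C_{(p,q)}$, then its image in $X$ has a $(p,q)$-cusp at the node, and the class $A$ of the image gives a perfect class $(A;p,q)$. We call these perfect classes \emph{curve classes}. For distinct curve classes,
\begin{equation}\label{eq:curves}
A^2=pq-1,\qquad c_1\cdot A=p+q,\qquad A\cdot A'\geq\min(pq',p'q).
\end{equation}

A \emph{concave polygon} $\Omega\subset\R^2_{\geq0}$ is the region under the graph of a convex, decreasing, piecewise linear function joining $(0,t')$ to $(s',0)$. Let $h_\Omega(p,q)$ be the minimum of $qx+py$ on this graph. If the slopes are rational, choose $Y$ containing the rays of the outer edges. For a class $\omega'$ on $X$, put
$$\zeta(\omega',\Omega)=\pi^*\omega'-\sum_r h_\Omega(r)C_r.$$
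The usual toric computation gives
\begin{equation}\label{eq:zeta}
\zeta^2=\omega'^2-2\Area(\Omega),\qquad \zeta\cdot D=c_1\cdot\omega'-s'-t',\qquad \zeta\cdot C_r\geq0.
\end{equation}
The last number is the affine length of the corresponding edge. The area of the $(-1)$-curve belonging to a curve class is $\omega'(A)-h_\Omega(p,q)$.

For the triangle with $s'=zt'$ and $z\geq1$, we have $h_\Omega(p,q)=t'\min(p,qz)$ and $\zeta=\omega'-t'\sum w_j(z)e_j$. If $z$ is not an integer, then on the minimal such $Y$,
\begin{equation}\label{eq:D}
D=c_1-2e_1-e_2-\dots-e_{\lceil z\rceil},\qquad D^2=k-3-\lceil z\rceil.
\end{equation}

\begin{definition}
Let $\omega'$ be a forward class of positive square that is non-negative on all exceptional classes of $X$. The pair $(\omega',\Omega)$ is \emph{admissible} if $s'+t'\leq c_1\cdot\omega'$ and $\omega'(A)\geq h_\Omega(p,q)$ for all curve classes.\hfill$\Box$
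\end{definition}

Admissibility passes to smaller concave polygons.

\begin{prop}\label{prop:nef}
If $(\omega',\Omega)$ is admissible, then $2\Area(\Omega)\leq\omega'^2$. If moreover $\Omega$ has rational slopes, then $\zeta(\omega',\Omega)$ is nef.
\end{prop}

\begin{proof}
By approximation from inside and \eqref{eq:zeta}, it suffices to prove the second statement. We may assume that $Y$ has Picard number at least $3$. Suppose that $\zeta\cdot u<0$ for a generator $u$ of an extremal ray of the closed cone of curves. We use the standard facts on such rays \cite[\S1.3]{KM}.

If $u^2<0$, then the ray is spanned by an irreducible curve of negative square. But $\zeta$ is non-negative on all of these, by the list above. Hence $u^2\geq0$, and $u$ is nef.

A $K_Y$-negative extremal ray is spanned by a $(-1)$-curve, so $u\cdot K_Y=0$. Since $u$ is nef, it is then orthogonal to every $C_r$. Thus $u=\pi^*u_0$ with $u_0$ in the closed forward cone, and $\zeta\cdot u=\omega'\cdot u_0\geq0$. This is a contradiction.
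\end{proof}

\subsection{Proof of Theorem \ref{thm:visible}}
(i) Let $(A;p,q)$ be perfect and $a$ rational. Take a toric blow-up containing the rays of both $p/q$ and $a$. The exceptional class of $(A;p,q)$ pairs with $\omega-t'\sum w_j(a)e_j$ to give $\omega(A)-t'\min(p,qa)$. Theorem \ref{thm:formula} and continuity give $c_X\geq\cperf$.

Conversely, let $X$ be closed, $a$ rational and $\sigma\geq\max(\cperf(a),\ell_X(a))$. The triangle with intercepts $a/\sigma$ and $1/\sigma$ is admissible for $\omega$, so its class is nef. Exceptional classes are effective by Riemann--Roch. Hence $c_X(a)\leq\sigma$, and the case of irrational $a$ follows by continuity. For $X$ of infinite type, $c_X$ is the supremum of the functions obtained by truncating the weights, and the same bound applies to each truncation. Finally, $\ell_X<\nu_X$ on $[1,a_0)$.

(ii) Rescale so that $\sigma=1$, and let $T$ be the triangle of $E(a,1)$. A slightly larger triangle $T'$ of rational slope is admissible. Proposition \ref{prop:nef}, applied with $\Omega$ empty, shows that all classes near $\omega$ are nef, so $\omega$ is ample. Therefore some class $\pi^*\omega-\sum\eps_rC_r$ is ample on $Y$. A convex combination of it with $\zeta(\omega,T')$ is an ample class $\zeta(\omega,\Omega)$ with $\Omega\supset T$.

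Take a K\"ahler form in this class. By \cite{LMN}, an anticanonical cycle of symplectic spheres is, after a symplectic isotopy, the boundary divisor of an almost toric fibration. Near the chain $\bigcup C_r$, the base is determined by self-intersections and areas. It therefore agrees with the complement of $\Omega$ in the quadrant near the outer boundary of $\Omega$.

Gluing $\Omega$ back in gives the base of an almost toric manifold \cite{Sym}, which is a blow-down of $Y$ along the classes $e_j$. It is symplectomorphic to $X$, by the uniqueness of symplectic forms in a given class on a rational surface \cite{Mc98,LL}.\hfill$\Box$

\section{Existence of Steps near the Accumulation Point}\label{sec:steps}

From now on, $a_0$ exists and is unobstructed. The idea is to perturb $\omega$ so that the perimeter grows much faster than the volume. We spend the extra perimeter on a thin wedge attached to one corner of the triangle of $E(s,t)$. The enlarged polygon has too much area, so by Proposition \ref{prop:nef} some curve class obstructs it. That class gives a step on the corresponding side of $a_0$.

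\subsection{Steep Sides}
For a perfect class put
$$\Delta=|pt-qs|,\qquad \eta=\omega(A)-\min(pt,qs)\geq0.$$
For $0<f<1$, consider the following point of the hypotenuse and function of $z$:
$$o_f=((1-f)s,\,ft),\qquad L_f(z)=\frac{z}{ftz+(1-f)s}.$$
The triangle with intercepts $z/L_f(z)$ and $1/L_f(z)$ has $o_f$ on its hypotenuse. We have $L_f(a_0)=1/t$ and $L_f'(a_0)=(1-f)/s$, whereas $\nu_X'(a_0)=1/(2s)$. For a right class, the value of $qx+py$ at $o_f$ is $qs+f\Delta$.

\begin{definition}
Let $0<f<1/2$. The right side of $a_0$ is \emph{$f$-steep} if there are right classes with $\eta<f\Delta$ whose centres are arbitrarily close to $a_0$. The definition for the left side is the same, using left classes.\hfill$\Box$
\end{definition}

\begin{lemma}\label{lem:steep}
If a side is $f$-steep, then $a_0$ is irrational, and $c_X$ does not equal $\nu_X$ on any interval adjacent to $a_0$ on that side. If the right side is $f$-steep and $c_X$ is linear on $[a_0,a_0+\delta]$, then its slope is at least $(1-f)/s$.
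\end{lemma}

\begin{proof}
Let $z$ be the centre of a class with $\eta<f\Delta$. Then $c_X(z)\geq p/\omega(A)$. This exceeds $L_f(z)$ for a right class and $L_{1-f}(z)$ for a left class. The claims about $c_X$ follow.

Put $u=\min(pt,qs)$. By \eqref{eq:hodge},
$$u(u+\Delta)-V=V(pq-1)\leq\omega(A)^2<(u+f\Delta)^2,$$
so $\Delta\,((1-2f)u-f^2\Delta)<V$. As the centres tend to $a_0$, we have $u\to\infty$ and $\Delta/u\to0$. Hence $0<\Delta\to0$. This is impossible for rational $a_0$, since then the possible values of $\Delta$ are discrete.
\end{proof}

\begin{prop}\label{prop:infinite}
If $X$ is of infinite type, then each side of $a_0$ either has a tight class or is $f$-steep for every $f\in(0,1/2)$.
\end{prop}

\begin{proof}
We treat the right side; for the left side, exchange the axes. Let $\omega_n$ be the class given by the first $n$ weights, and put $\sigma_n=\sum_{i>n}b_i$. Then
$$c_1\cdot\omega_n=P+\sigma_n,\qquad \omega_n^2\leq V+b_{n+1}\sigma_n.$$
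The concave polygon with outer vertices $(0,t)$, $o_f$, $(s+\sigma_n,0)$ satisfies the perimeter condition, and twice its area is $V+ft\sigma_n$. By Proposition \ref{prop:nef}, it is not admissible for $\omega_n$ once $b_{n+1}<ft$. So there is a perfect class with
$$\omega(A)<\min\{pt,\ (1-f)qs+fpt,\ q(s+\sigma_n)\}.$$
Since $\eta\geq0$, it is a right class, with $\eta<f\Delta$ and $\eta<q\sigma_n$. By \eqref{eq:hodge}, $p/q\leq q^{-2}+(s+\sigma_n)^2/V$.

Let $n\to\infty$. If $q$ is unbounded, a subsequence of the centres tends to $a_0$. Otherwise one pair $(p,q)$ recurs with $\eta\to0$, and Lemma \ref{lem:local}(ii) gives a tight right class.
\end{proof}

\subsection{Perturbation of a Closed Target}\label{ssec:perturb}
Let $X$ be closed, and let $\mathcal T$ be the set of tight curve classes with centre at most $a_0$.

This set is finite. Indeed, \eqref{eq:curves} gives
$$A^\perp\cdot A'^\perp\geq\min(pq',p'q)-pp'/a_0\geq0$$
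for distinct members. A negative definite space contains only finitely many nonzero vectors with this property. Moreover $A^\perp=0$ forces $p/q<a_0$, and the last inequality is strict for two left classes, so at most one member has $A^\perp=0$.

\begin{definition}
A \emph{relation} is an identity
$$\omega=\alpha' t\,c_1+\sum_{A\in\mathcal T}\kappa_AA,\qquad \alpha',\kappa_A\geq0.$$
Let $\alpha$ be the largest $\alpha'$ occurring in a relation, and put $\alpha=0$ if there is no relation.\hfill$\Box$
\end{definition}

Pairing a relation with $\omega$ gives
\begin{equation}\label{eq:pair}
\alpha' t(s+t)+t\sum\kappa_Ap_A=st.
\end{equation}
So the maximum exists, and $\alpha\leq s/(s+t)$.

\begin{prop}\label{prop:perturb}
Suppose that no right curve class is tight. Let $0<f<1/2$ and $\delta>0$, and suppose that $\eta\geq f\Delta$ for all curve classes with centre in $(a_0,a_0+\delta)$. Let $\rho$ satisfy
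$$\rho>f/(1-f),\qquad \alpha(1+\rho)<1,$$
and let $\Omega_\eps$ have outer vertices $(0,(1-\eps)t)$, $o_f$, $((1+\rho\eps)s,0)$. Then there are classes $\gamma$, with $\omega\cdot\gamma>0$ arbitrarily small, such that $(\omega+\eps\gamma,\Omega_\eps)$ is admissible for all small $\eps>0$.
\end{prop}

\begin{proof}
The polygon $\Omega_\eps$ is concave for small $\eps$, because $(1-f)\rho>f$. We first solve
\begin{equation}\label{eq:farkas}
\omega\cdot\gamma=0,\qquad c_1\cdot\gamma>\rho s-t,\qquad A\cdot\gamma>-p_At\quad(A\in\mathcal T).
\end{equation}
If there were no solution, Farkas' lemma would give $\alpha',\kappa_A\geq0$, not all zero, such that $\alpha'tc_1+\sum\kappa_AA$ is a multiple of $\omega$ and
$$\alpha't(\rho s-t)-t\sum\kappa_Ap_A\geq0.$$
Pairing with $\omega$ shows that the multiple is positive, so after rescaling we have a relation. By \eqref{eq:pair}, the inequality reads $\alpha'(1+\rho)\geq1$, contrary to the hypothesis.

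Now add a small positive multiple of $\omega$ to a solution $\gamma$. The two strict inequalities persist, and $\omega\cdot\gamma>0$. For small $\eps$, the class $\omega_\eps=\omega+\eps\gamma$ is symplectic, and the perimeter condition holds by \eqref{eq:farkas}. It remains to show that every curve class satisfies
$$\omega_\eps(A)\geq h_\eps:=\min\{(1-\eps)pt,\ (1-f)qs+fpt,\ (1+\rho\eps)qs\}.$$
Put $u=\min(pt,qs)$, so that $h_\eps\leq(1+\rho\eps)u$. We distinguish two kinds of curve classes.

\emph{Classes with $\gamma\cdot A\geq0$ and centre less than $a_0+\delta$.} Here $\omega_\eps(A)\geq\omega(A)\geq h_\eps$, by $\eta\geq0$ when the centre is at most $a_0$, and by the hypothesis otherwise.

\emph{All other classes.} If $\gamma\cdot A<0$, then $A$ lies outside a fixed conical neighbourhood of $\omega$, so $\omega(A)^2\geq(1+3c)VA^2$ for a fixed $c\in(0,1)$. If the centre is at least $a_0+\delta$, then $pqV\geq(1+3c)u^2$, after decreasing $c$. In both cases
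$$\omega(A)^2\geq(1+3c)(u^2-V).$$
Hence $\omega(A)\geq(1+c)u$ with finitely many exceptions. On the forward cone $|\gamma\cdot A|\leq C\omega(A)$, so the required inequality holds outside the exceptions, for $\eps$ below a uniform bound. Each exception either has $\eta>0$ or belongs to $\mathcal T$. In the first case the inequality holds for small $\eps$, and in the second it follows from \eqref{eq:farkas}.
\end{proof}

\begin{prop}\label{prop:closed}
Let $X$ be closed.
\begin{itemize}
\item[(i)] If there is no tight right class, then the right side is $f$-steep whenever $\alpha<f<1/2$.
\item[(ii)] If $a_0>1$ and there is no tight left class, then the left side is $f$-steep whenever $t/(s+t)<f<1/2$.
\end{itemize}
\end{prop}

\begin{proof}
If (i) fails for some $f$, then Proposition \ref{prop:perturb} applies. Since $f>\alpha$, we can take $\rho>(1-f)/f$. Then
$$2\Area(\Omega_\eps)=V\big(1+\eps(f\rho-1+f)\big),\qquad \omega_\eps^2=V+2\eps\,\omega\cdot\gamma+O(\eps^2).$$
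For $\omega\cdot\gamma$ small, this contradicts Proposition \ref{prop:nef}.

Nothing in this subsection uses $s\geq t$. Exchanging $s$ with $t$ and $p$ with $q$ proves (ii), since the corresponding constant $\alpha$ is at most $t/(s+t)$ by \eqref{eq:pair}.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:sides}}
We need one more statement, which is proved in Section \ref{sec:relations}.

\begin{thm}\label{thm:relation}
Let $X$ be closed, with no tight right class and with $\alpha>0$. If $X$ is monotone, or $a_0$ is rational, or $X$ is a rescaling of some $M_\lambda$, then $X$ has no descending staircase. Otherwise it has one.\hfill$\Box$
\end{thm}

{\bf Tight classes.} A tight left class gives $c_X\geq1/t=c_X(a_0)$ on $[p/q,a_0]$, and equality holds because $c_X$ is non-decreasing. A tight right class gives $c_X(z)\geq z/s$ on $[a_0,p/q]$, and equality holds because $c_X(z)/z$ is non-increasing. So a side with a tight class has no staircase.

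{\bf The left side.} Suppose that $a_0>1$ and there is no tight left class. By Proposition \ref{prop:infinite} or \ref{prop:closed}, the left side is $f$-steep for some $f$. In particular, $a_0$ is irrational.

If there were no ascending staircase, then by Lemmas \ref{lem:local} and \ref{lem:steep}, $c_X$ would be linear on some $[a_0-\delta,a_0]$. There it equals $\cperf$. So on a subinterval it equals either $p/\omega(A)$, for a class whose centre is less than $a_0$, or $qz/\omega(A)$. The second is impossible, since the line $z/s$ lies below $\nu_X$ to the left of $a_0$. The first gives $\omega(A)=pt$, so the class is tight. This is a contradiction, and there is an ascending staircase.

{\bf The right side.} Suppose that there is no tight right class. The case of closed $X$ with $\alpha>0$ is Theorem \ref{thm:relation}. It includes all monotone $X$. It also includes all $M_\lambda$: in Example \ref{ex:M} the conic through the node of $D$ makes $(A;1,1)$ a curve class, so $\alpha\geq1/2$.

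In the remaining cases, the right side is $f$-steep for every $f\in(0,1/2)$, so $a_0$ is irrational. If there were no descending staircase, $c_X$ would be linear just to the right of $a_0$, with slope at least $1/s$. Then $c_X(z)=z/s>\ell_X(z)$, so $c_X=\cperf$ there. On a subinterval we would have $z/s=qz/\omega(A)$ for a right class, which would be tight. Hence there is a descending staircase.

Together with Theorem \ref{thm:acc}, this proves Theorem \ref{thm:sides}. To deduce Theorem \ref{thm:main}, recall that each $M_\lambda$ has a tight left class. A monotone target has none: there $\omega=\frac{st}{s+t}c_1$, so $\omega(A)=pt$ forces $p/q=a_0$.\hfill$\Box$

\section{Relations and their Monodromy}\label{sec:relations}

This section proves Theorem \ref{thm:relation}. We rescale so that $t=1$, write $a=a_0=s$, and use $z$ for the variable. Thus $V=a$ and $P=1+a$. The Hodge index inequality $P^2\geq kV$ gives $a+1/a\geq k-2$, and so $a\geq k-3$.

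{\bf Monotone targets.} Here $a+1/a=k-2$, so $k-3\leq a<k-2$. A perfect class has $\omega(A)=(p+q)P/k$, and hence
$$\cperf(z)\leq\frac{kz}{P(1+z)}\leq\ell_X(z)\qquad\text{for }z\geq a.$$
By \eqref{eq:D}, the curve $D$ is exceptional for $z\in(k-3,k-2)$, and its obstruction is $\ell_X$. Theorem \ref{thm:visible} gives $c_X=\ell_X$ on $[a,k-2]$, so there is no descending staircase.

From now on $X$ is not monotone. We fix a relation with the maximal coefficient $\alpha>0$:
\begin{equation}\label{eq:rel}
\omega=\alpha c_1+\sum_{i=1}^n\kappa_iA_i,\qquad n\geq1,\quad\kappa_i>0.
\end{equation}
The rays $r_i=(p_i,q_i)$ are ordered so that $p_i/q_i$ is non-decreasing. Pairing with $\omega$ and with $c_1$ gives
\begin{equation}\label{eq:sums}
\sum\kappa_ip_i=a-\alpha(1+a),\qquad \sum\kappa_iq_i=1+\alpha(1+a-k).
\end{equation}

\subsection{Arithmetic of a Relation}

\begin{lemma}\label{lem:relation}
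\begin{itemize}
\item[(i)] All the $A_i$ are left classes, and $A_i\cdot A_j=p_iq_j$ for $i<j$.
\item[(ii)] Every tight left curve class is one of the $A_i$.
\item[(iii)] Every right curve class satisfies $\eta\geq\alpha\Delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $A,A'\in\mathcal T$ be distinct and not both of centre $a$. Write $A\cdot A'=\min(pq',p'q)+e$, with $e\geq0$ an integer. Since $q\geq p/a$ and $q'\geq p'/a$, with one inequality strict,
$$(A+A')^2>(p+p')^2/a+2e-2.$$
By \eqref{eq:hodge}, the left side is at most $(p+p')^2/a$. So $e=0$.

Write $\omega=W+B$, where $B$ collects the terms of \eqref{eq:rel} of centre $a$. The intersection numbers just found give $W\cdot B=\omega(W)\omega(B)/a$. Hence $W^2=\omega(W)-W\cdot B=\omega(W)^2/a$. This is equality in \eqref{eq:hodge}, so $W$ is a multiple of $\omega$. If $B\neq0$, rescaling $W$ gives a relation with a larger $\alpha$. This proves (i).

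A curve class that is not among the $A_i$ satisfies
$$\omega(A)\geq\alpha(p+q)+\sum\kappa_i\min(p_iq,pq_i).$$
For a left class we have $q>p/a$ and $q_i>p_i/a$, so by \eqref{eq:sums} the right side exceeds $p$. This proves (ii). For a right class it equals $\alpha p+(1-\alpha)qa$, which is (iii).
\end{proof}

Put $v=(a,1)$ and $\Lambda=(1-\alpha)/\alpha$. Define matrices in $SL(2,\Z)$ and quadratic forms by
$$S_j(u)=u-\det(u,r_j)\,r_j,\qquad G_j=\begin{pmatrix}k-2&-1\\1&0\end{pmatrix}S_1\cdots S_j,\qquad Q_j(u)=\det(u,G_ju).$$
Up to sign, $G_j$ is the affine monodromy of the boundary cycle once the first $j$ cuspidal curves are contracted, but we only use the formulas. We have $Q_0(p,q)=p^2-(k-2)pq+q^2$, and
\begin{equation}\label{eq:trace}
Q_j(r_j)=Q_{j-1}(r_j),\qquad \tr G_j=\tr G_{j-1}+Q_{j-1}(r_j).
\end{equation}

\begin{prop}\label{prop:dichotomy}
We have $G_nv=\Lambda^{-1}v$, and one of the following holds.
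\begin{itemize}
\item[(P)] $\alpha=1/2$, $n=1$, $k\geq4$ and $Q_0(r_1)=4-k$.
\item[(H)] $\Lambda>2$, the number $a$ is irrational, $Q_0(r_1)>0$ and $\Lambda+\Lambda^{-1}\geq k-1$.
\end{itemize}
\end{prop}

\begin{proof}
Put $u_j=(1-\alpha)v-\sum_{i>j}\kappa_ir_i$. By \eqref{eq:sums}, $u_0=\alpha(1,k-2-a)$. Pairing \eqref{eq:rel} with $A_j$ gives
$$p_j=\alpha(p_j+q_j)+q_j\sum_{i\leq j}\kappa_ip_i+p_j\sum_{i>j}\kappa_iq_i-\kappa_j.$$
Using \eqref{eq:sums} again, this becomes
\begin{equation}\label{eq:kappa}
\kappa_j=\det(u_j,r_j)=\det(u_{j-1},r_j).
\end{equation}
Hence $S_ju_j=u_{j-1}$, and $G_ju_j=G_0u_0=\alpha v$ for all $j$. The case $j=n$ is the eigenvector equation.

We record two sign conditions. First,
$$Q_{j-1}(v)-Q_j(v)=\det(v,r_j)\det(v,G_{j-1}r_j)=(q_ja-p_j)\kappa_j/\alpha>0.$$
Since $Q_n(v)=0$, we obtain
\begin{equation}\label{eq:sign1}
Q_j(v)>0\qquad\text{for }j<n.
\end{equation}

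Second, let $\phi_j(u)$ be the second coordinate of $G_ju$. Then $\phi_j(u_j)=\alpha$, $\phi_j(r_j)=\phi_{j-1}(r_j)$ and $\phi_0(r_1)=p_1$. Cramer's rule and \eqref{eq:kappa} give
$$\kappa_jr_{j+1}=\kappa_{j+1}r_j+\det(r_{j+1},r_j)u_j,$$
with non-negative coefficients. By induction, $\phi_{j-1}(r_j)>0$ for all $j$. Now $Q_j(1,0)=\phi_j(1,0)=Q_{j-1}(1,0)-q_j\phi_{j-1}(r_j)$, so
\begin{equation}\label{eq:sign2}
Q_j(1,0)\leq Q_1(1,0)=1-p_1q_1\leq0\qquad\text{for }j\geq1.
\end{equation}
Thus $z\mapsto Q_j(z,1)$ is concave for $j\geq1$. Put $d=Q_0(r_1)$.

\emph{Suppose that $d>0$.} If $Q_{j-1}(r_j)>0$, then $Q_j(z,1)$ is positive at $p_j/q_j$ and non-negative at $a$. By concavity, it is positive on $[p_j/q_j,a)$. By induction, all the numbers $Q_{j-1}(r_j)$ are positive. So $\tr G_n\geq k-1$ by \eqref{eq:trace}.

Moreover, $Q_n(z,1)$ has negative derivative at its root $a$. This derivative is
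$$\det\big((1,0),G_nv\big)+\det\big(v,G_n(1,0)\big)=\Lambda^{-1}-\Lambda.$$
So $\Lambda>1$, and $\Lambda+\Lambda^{-1}$ is an integer at least $3$. Hence $\Lambda>2$ is irrational, and so is $a$. This is (H).

\emph{Suppose that $d\leq0$.} Then $k\geq4$. Among the positive integer solutions of $Q_0(p,q)=d$, take one with minimal sum and $p\geq q$. The other root $p'=(q^2-d)/p$ is a positive integer, so $p'\geq p$. Therefore $(4-k)q^2-d=(q-p)(q-p')\geq0$, which gives $d\leq4-k$.

So $\tr G_1=k-2+d\leq2$. On the other hand, $\tr G_1+2=(c_1\cdot A_1)^2-c_1^2A_1^2\geq0$ by the Hodge index theorem. The discriminant $(\tr G_1)^2-4$ of $Q_1$ is thus non-positive, and $Q_1$ is semi-definite. It is non-positive at $r_1$ and at $(1,0)$, hence everywhere. By \eqref{eq:sign1}, $n=1$. Since $G_1$ has a positive real eigenvalue, $\tr G_1=2$ and $\Lambda=1$. This is (P).
\end{proof}

\subsection{Finiteness of High Obstructions}
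In both cases $\alpha\leq1/2$. The next lemma controls all exceptional classes, perfect or not.

\begin{lemma}\label{lem:finite}
Let $0<f<\alpha$. There are $C,\delta>0$ such that, if $\bE=A-\sum m_je_j$ satisfies $\mu_{\bE}(z)\geq L_f(z)$ for some $z\in(a,a+\delta)$, then $\omega(A)\leq C$.
\end{lemma}

\begin{proof}
Choose $f'\in(f,\alpha)$. By Lemma \ref{lem:relation}(iii), Proposition \ref{prop:perturb} applies to $f'$, with $\rho=1$ if $\alpha<1/2$, and with any $\rho\in(f'/(1-f'),1)$ in general. Given $z>a$ close to $a$, define $\eps$ by $L_{f'}(z)=1/(1-\eps)$.

The triangle with intercepts $z/L_{f'}(z)$ and $1/L_{f'}(z)$ lies in $\Omega_\eps$, so it is admissible for $\omega+\eps\gamma$. By Proposition \ref{prop:nef} and continuity in $z$,
$$\sum m_jw_j(z)\leq L_{f'}(z)\big(\omega(A)+\eps\,\gamma\cdot A\big).$$
We have $L_f(z)\geq(1+c\eps)L_{f'}(z)$, with $c>0$ independent of $\gamma$. So $\mu_{\bE}(z)\geq L_f(z)$ implies $\gamma\cdot A\geq c\,\omega(A)$.

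Also $L_f(z)>\nu_X(z)$, so Lemma \ref{lem:local}(i) gives
$$\gamma\cdot A\leq\frac{\omega\cdot\gamma}{V}\,\omega(A)+\sqrt{-(\gamma^\perp)^2}.$$
Choosing $\gamma$ with $\omega\cdot\gamma<cV/2$ bounds $\omega(A)$.
\end{proof}

\subsection{The Parabolic Case}
Assume (P), and write $(A;p,q)$ for the single class in the relation. We show that there is no descending staircase, and that $a$ is rational unless $X=M_\lambda$.

Equation \eqref{eq:kappa} gives $2\kappa_1=\Delta=q-(k-2-a)p$. Together with $Q_0(p,q)=4-k$, this yields
\begin{equation}\label{eq:par}
2\omega=c_1+\Delta A,\qquad (p-q)\Delta=k-4,\qquad (p-q)^2=(k-4)(pq-1).
\end{equation}
If $k\geq5$, then $\Delta$ is rational, and so is $a$. If $k=4$, then $p=q=1$, and $A$ is the class of a conic bundle. Thus $X=M_\lambda$ with $\lambda=1+\Delta/2$. Conversely, $M_\lambda$ has $\alpha\geq1/2$, so it does not fall under (H).

\begin{remark}
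For $M_\lambda$, the identity in Example \ref{ex:M} and \eqref{eq:curves} show that every other curve class $(A';p',q')$ has
$$\omega(A')\geq\tfrac12(p'+q')+(\lambda-1)\min(p',q')\geq\min(p',q'a).$$
So the triangle of $E(a,1)$ is admissible, and $a$ is unobstructed, as claimed in that example.\hfill$\Box$
\end{remark}

{\bf Non-integer $a$.} We find an exceptional class whose obstruction near $a$ is $(x+z)/(x+a)$, with $x<a$.

If $k\geq5$, then \eqref{eq:par} gives $p>q$ and $\Delta=(p-q)/(pq-1)\leq q$. Hence $k-3<a<k-2$. By \eqref{eq:D}, the curve $D$ is exceptional, and it gives $x=1$.

If $k=4$, put $j=\lfloor a\rfloor$, so that $D^2=-j$. Contract successively the $(-1)$-curve $A-e_1$ and the curves $e_1-e_2,\dots,e_{j-1}-e_j$. This turns $D$ into a $(-1)$-curve, whose total transform is
$$c_1+(j-1)A-2(e_1+\dots+e_j)-e_{j+1}.$$
It gives $x=j$.

In both cases the slope $1/(x+a)$ exceeds $1/(2a)$. So $c_X\geq L_f$ just to the right of $a$, for some $f<1/2=\alpha$. By Lemmas \ref{lem:finite} and \ref{lem:local}, $c_X$ is a maximum of finitely many piecewise linear functions there.

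{\bf Integer $a$.} We show that $c_X(z)=(z+a)/(2a)$ on $[a,a+1]$.

Let $Y_0$ be the toric blow-up for the slope $a$. Its chain is $C_i=e_i-e_{i+1}$ for $i<a$, together with $C_a=e_a$. The class $F=2\omega-2\sum_{i\leq a}e_i$ is integral by \eqref{eq:par} and nef by Proposition \ref{prop:nef}. It has $F^2=0$ and $c_1\cdot F=2$, so it is the fibre class of a ruling. The exceptional class $F-e_{a+1}$ gives $c_X(z)\geq(z+a)/(2a)$.

For the upper bound, let $z=a+\eps$ be rational with $0<\eps<1$, and put $t'=2a/(z+a)$. The class $\omega-t'\sum_{i\leq a}e_i$ is represented by the effective divisor
$$Z=\tfrac12F_0+(1-t')\sum_{i\leq a}iC_i,$$
where $F_0$ is a smooth fibre transverse to $C_a$. The coefficient of $C_a$ is $t'\eps/2$. The divisor $Z$ has degree $0$ on $C_i$ for $i<a$, degree $t'$ on $C_a$, and degree $t'\eps$ on $F_0$.

At one point of $C_a\cap F_0$, perform the toric blow-ups for the triangle with legs $t'$ along $C_a$ and $t'\eps$ along $F_0$. Subtracting the weights of this triangle from $Z$ gives the class $\omega-t'\sum w_j(z)e_j$. The point $(1/2,\,t'\eps/2)$ lies above the hypotenuse, since $t'<1$. So this class is effective, and it is supported on $F_0$, the $C_i$ and the new exceptional curves. It is non-negative on each of these curves, so it is nef. Hence $c_X(z)\leq1/t'$.

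\subsection{The Hyperbolic Case}
Assume (H), and suppose that there is no descending staircase. The right side is $f$-steep for all $f\in(\alpha,1/2)$, by Proposition \ref{prop:closed}. By Lemmas \ref{lem:local} and \ref{lem:steep}, $c_X$ is linear just to the right of $a$, with slope at least $(1-\alpha)/a$. On a subinterval it equals some $\mu_{\bE}$. Therefore
\begin{equation}\label{eq:line}
c_X(z)=\frac{x+yz}{x+ya},\qquad x,y\in\Z,\quad y>0,\qquad \frac xy\leq\frac a\Lambda.
\end{equation}
Put $g=\lceil a\rceil+3-k$, so that $D^2=-g$ by \eqref{eq:D}. If $g\leq1$, then $a<k-2$, and (H) gives $\Lambda+\Lambda^{-1}>a+a^{-1}$. Thus
\begin{equation}\label{eq:g}
g\leq1\quad\Longrightarrow\quad\Lambda>a.
\end{equation}
We rule out both equality and strict inequality in \eqref{eq:line}.

{\bf Equality.} Here the first coordinate $a/\Lambda$ of $G_nv$ is rational. Since $a$ is irrational and $G_n\in SL(2,\Z)$, the first row of $G_n$ must be $(0,1)$. So $\Lambda=a$, $c_X=\ell_X$ to the right of $a$, and $g\geq2$.

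Near a given point $z>a$, finitely many perfect obstructions reach $\ell_X$, and each meets it at most twice. So we can choose a rational $z$, close to $a$, at which every curve class is strictly below $\ell_X(z)$. The class $\zeta$ of the triangle with intercepts $z/\ell_X(z)$ and $1/\ell_X(z)$ is nef and has positive square.

As $c_X(z)>\nu_X(z)$, some exceptional class has $\zeta$-area zero. It is effective, its components have $\zeta$-area zero, and one of them is $K$-negative. So some $(-1)$-curve has area zero. On the minimal toric blow-up, the only $(-1)$-curve in the cycle is the last exceptional curve, which has positive area. The $(-1)$-curves outside the cycle have positive area by the choice of $z$. This is a contradiction.

{\bf Strict inequality.} Here $c_X\geq L_f$ to the right of $a$ for some $f<\alpha$. By Lemma \ref{lem:finite}, a single exceptional class $N$ has $\mu_N=c_X$ on an interval $[a,a+\delta]$.

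Let $Y$ be obtained from sufficiently many of the toric blow-ups for the slope $a$, so that $N$ is a class on $Y$. Let $\zeta$ be the truncation of $\omega-\sum w_j(a)e_j$ to $Y$. It is the class of a concave polygon inside the triangle of $E(a,1)$. So it is nef, it has positive square, and $\zeta\cdot N=0$.

The curves of $\zeta$-area zero span a negative definite lattice. They are:
\begin{itemize}
\item[-] the curve $D$;
\item[-] the curves $C_r$, except for the two whose rays are adjacent to $v$; these have self-intersection at most $-2$;
\item[-] the $(-1)$-curves of those tight left curve classes whose rays occur in $Y$.
\end{itemize}
Write $N$ as an effective sum of these curves, with coefficient $y_0$ on $D$ and coefficients $x_i$ on the curves of the $A_i$. The curves $C_r$ in the list keep area zero for nearby slopes. Computing $\mu_N$ from \eqref{eq:zeta}, we find $y_0>0$ and
\begin{equation}\label{eq:ratio}
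\frac xy=1+\frac1{y_0}\sum x_ip_i.
\end{equation}
If $g\leq1$, then \eqref{eq:g} contradicts $x/y<a/\Lambda$. So $g\geq2$.

The class $N$ is the total transform of a $(-1)$-curve. Indeed, since $K\cdot N<0$, the support of $N$ contains a $(-1)$-curve $C$. If $N\neq C$, negative definiteness forces $N\cdot C=0$, and we can contract $C$ and repeat. Consequently $N\cdot C=0$ for all components $C$ of $N$ except one, for which $N\cdot C=-1$.

Cut the boundary cycle between the two curves adjacent to $v$. List the resulting chain as $B_j$, starting with the rays of slope $p/q>a$, passing through $B_0=D$, and ending with the rays of slope $p/q<a$. Let $y_j$ be the coefficient of $B_j$ in $N$. Both end coefficients are zero. The curves of the $A_i$ meet only components $B_j$ with $j>0$.

If $B_j$ is not an end and meets no curve $A_i$ in the support of $N$, then
$$y_{j+1}-y_j=(y_j-y_{j-1})+(-B_j^2-2)y_j+N\cdot B_j.$$
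The first nonzero increment is at least $1$, and $N\cdot B_j$ is negative at most once. So the $y_j$ are non-decreasing until we reach a component $B_j$ that meets a curve $A_i$ in the support. The equation at $D$ also gives $y_1\geq(g-1)y_0$.

Such a component $B_j$ exists, because the last coefficient is zero. Since $N$ is non-positive on the curve of $A_i$, we get $x_i\geq y_j\geq(g-1)y_0$. By \eqref{eq:ratio},
$$x/y\geq1+(g-1)p_i.$$

Finally, \eqref{eq:hodge} gives $a(p_lq_l-1)\leq p_l^2$ for every $l$. As $a>1$, this implies $p_l\geq q_l$.
\begin{itemize}
\item[-] If $p_i\geq2$, then $a\leq2p_i$. Hence $x/y>a/2>a/\Lambda$.
\item[-] If $p_i=1$, then $r_i=r_1=(1,1)$, and $4-k=Q_0(r_1)>0$. Hence $x/y\geq g\geq\lceil a\rceil>a/\Lambda$.
\end{itemize}
Both cases contradict \eqref{eq:line}. So there is a descending staircase in case (H). This proves Theorem \ref{thm:relation}, and with it Theorems \ref{thm:main} and \ref{thm:sides}.\hfill$\Box$

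\end{document}
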